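# Coulomb and gravitational particles with vanishing noise: the three-dimensional Vlasov–Poisson limit and its Gaussian fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ point particles in $\mathbb R^3$ with independent initial data. They interact through the exact Coulomb or Newton force and feel independent velocity noises of amplitude $\sigma_N$. For $\sigma_N\ge N^{-1/3+\kappa}$ we prove quantitative propagation of chaos on every finite time interval. When $\sigma_N\to0$, this derives the collisionless Vlasov–Poisson equation with no cutoff in the force. For $\sigma_N\ge N^{-1/6+\kappa}$ we also prove a central limit theorem. In the presence of a common factor, the limit is a Gaussian mixture.

## 1. Introduction

### The model

Let $\phi(x)=\gamma/|x|$ and $K=-\nabla\phi$ on $\mathbb R^3$, where $\gamma$ has either sign. Let $f_0\in C_c^\infty(\mathbb R^6)$ be a probability density. The particles $Z_i=(X_i,V_i)$ solve

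$$dX_i=V_i\,dt,\qquad dV_i=\Big(A_t(X_i)+\frac1N\sum_{j\ne i}K(X_i-X_j)\Big)dt+\sigma_N\,dB_i. \tag{1}$$

The $Z_i(0)$ are i.i.d. with law $f_0$ and independent of the independent Brownian motions $B_i$. The external force $A$ is càdlàg in $t$ and bounded together with all its $x$-derivatives. The main case is $A=0$. The solution is defined up to its first singularity and extended arbitrarily afterwards. We write $\mu_t=\frac1N\sum_i\delta_{Z_i(t)}$ and assume $0<\sigma_N\to\sigma_\infty\in[0,\infty)$.

The mean-field particles $\bar Z_i$ have the same initial data and solve

$$d\bar X_i=\bar V_i\,dt,\qquad d\bar V_i=(A_t+E^N_t)(\bar X_i)\,dt+\sigma_N\,dB_i,\qquad E_t^N=K*f^N_t. \tag{2}$$

Here $f_t^N$ is the law of $\bar Z_i(t)$, and convolutions act on the spatial marginal. Thus $f^N$ solves, with $\sigma=\sigma_N$,

$$\partial_tf+v\cdot\nabla_xf+(A+K*f)\cdot\nabla_vf=\tfrac{\sigma^2}2\Delta_vf. \tag{3}$$

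This is the Vlasov–Poisson equation if $\sigma=0$, and the Vlasov–Poisson–Fokker–Planck equation if $\sigma>0$. We fix $T<\infty$ and assume:

**(H)** Equation (2) has a solution on $[0,T]$ for each $N$, and $\sup_{N,\,t\le T}\|E^N_t\|_\infty<\infty$.

**If $A=0$, then (H) holds for every $T$** (Lemma 4). Under (H), $f^N$ converges to a smooth solution $f^\infty$ of (3) with $\sigma=\sigma_\infty$.

### Previous results

For regular forces, the mean-field limit and central limit theorem go back to Braun–Hepp [3] and, for diffusions, to Sznitman [20] and Shiga–Tanaka [19]. Budhiraja, Kira and Saha [6] added a common factor and obtained Gaussian mixtures, for bounded Lipschitz coefficients. The central physical example, the three-dimensional Coulomb force, lies far outside these theories. The best results I know for singular forces are the following.

- **With a cutoff.** The Coulomb limit is known when the force is regularized at an $N$-dependent scale [16, 13, 9].
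- **Weaker singularities.** Bresch–Duerinckx–Jabin [4] treat $K\in L^2_{\rm loc}$. The two-dimensional Coulomb limit is proved in [7, 1], with fluctuations in [1]. Hao–Zhang–Zhao [12] prove a central limit theorem for kernels in a kinetic Kato class.
- **Vanishing noise.** Nam and Nguyen [18] derive the Vlasov equation from (1), without a rate, for $\sigma_N^2=2N^{-a}$ with $\frac12<a<1$, and for forces $|K|\le C|x|^{-s}$ with $s<2$. They describe the Coulomb case $s=2$ as an outstanding open problem.
- **Fixed noise and repulsive force.** Building on Bresch–Jabin–Soler [5], Feng–Wang [10] and Jiang–Wu [14] treat the three-dimensional Coulomb force for short times. Jiang–Wu [15] reach every finite time, with total variation error $C^kN^{-ce^{-CT}}$ for $k$ particles. The non-repulsive case is posed as open in [5].
- **Near equilibrium.** Duerinckx–Jabin [8] derive the linearized Vlasov equation for small perturbations of Gibbs equilibrium, including the Coulomb case.

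### New results

**Theorem 1 (mean-field limit).** *Assume (H), and $\sigma_N\ge N^{-1/3+\kappa}$ for some $\kappa>0$ and all large $N$. For every $\theta>0$ there is $c>0$ such that the following holds for large $N$. There is an event $\Omega_N$ with $\mathbb P(\Omega_N)\ge1-N^{-c}$ on which (1) has no singularity in $[0,T]$, and*

$$\mathbb E\Big[1_{\Omega_N}\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\Big]\le N^{-1/3+\theta}\qquad(i\le N).$$

*For all $k\le N$ and $t\le T$,*

$$d_{TV}\big(\mathrm{Law}(Z_1(t),\dots,Z_k(t)),\,(f^N_t)^{\otimes k}\big)\le N^{-c}+kN^{-1/3+\theta}/\sigma_N .$$

*If $\sigma_\infty=0$, let $Z_i^{\rm VP}$ be the Vlasov–Poisson characteristic starting at $Z_i(0)$. Then, with probability tending to one,*

$$\frac1N\sum_i\sup_{t\le T}|Z_i(t)-Z_i^{\rm VP}(t)|\le C\sigma_N .$$

*In particular, $\mu_t$ converges weakly in probability to the Vlasov–Poisson solution.*

For $\chi\in C_b^\infty(\mathbb R^6)$ and $t\le T$, let $(\chi_s)_{s\le t}$ solve the adjoint of the linearization of (3):

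$$\Big(\partial_s+v\cdot\nabla_x+(A+K*f)\cdot\nabla_v+\tfrac{\sigma^2}2\Delta_v+\mathcal K_s\Big)\chi_s=0,\qquad\chi_t=\chi, \tag{4}$$

where $\mathcal K_s\chi(z')=\int K(x-x')\cdot\nabla_v\chi(z)f_s(z)\,dz$.

**Theorem 2 (central limit theorem).** *Assume (H), and $\sigma_N\ge N^{-1/6+\kappa}$ for some $\kappa>0$ and all large $N$. Then the finite-dimensional distributions of*

$$(t,\chi)\mapsto\sqrt N\,\langle\chi,\mu_t-f^N_t\rangle$$

*converge to those of a centered Gaussian field. Its covariance at $(t,\chi)$ and $(t',\chi')$ is*

$$\mathrm{Cov}_{f_0}(\chi_0,\chi_0')+\sigma_\infty^2\int_0^{t\wedge t'}\langle\nabla_v\chi_s\cdot\nabla_v\chi'_s,f^\infty_s\rangle\,ds,$$

*where (4) is solved with $f=f^\infty$ and $\sigma=\sigma_\infty$.*

**Corollary 3 (common factor).** *Let $A$ be random and independent of the $Z_i(0)$ and $B_i$. For example, $A_t(x)$ may be a function of $x$ and of a jump-diffusion $U_t$. If the hypotheses of Theorem 2 hold almost surely, its conclusion holds conditionally on $A$. The unconditional limit is the corresponding Gaussian mixture.*

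This follows by conditioning and dominated convergence. Unlike in [6], the particles do not act back on the factor.

Theorem 1 settles the Coulomb case of the model of [18] for $a<2/3$. To my knowledge, its attractive case and Theorem 2 are new even for fixed noise. **I do not treat $\sigma_N=0$**, nor noise below the stated thresholds.

### Method

We split the force at the interparticle distance $N^{-1/3}$ and stop the system when the long-range field leaves a small neighborhood of the mean field. The stopped marginals obey a hierarchy whose coupling constant is about $N^{-1/3}/\sigma_N$. We run this hierarchy with random weights that depend on all the untagged particles. This gives concentration estimates strong enough to show that the stopping time is not reached.

The use of $L^q$ hierarchies with energy weights comes from [5]. A near/far splitting at a fixed scale is used in [15]. The second-order Gronwall argument in Section 5 follows an idea of [16].

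## 2. The mean-field flow

From now on we write $\sigma,f,E$ for $\sigma_N,f^N,E^N$, and set $b=A+E$ and $\langle z\rangle=(1+|z|^2)^{1/2}$. Constants $C$ never depend on $N$ or on the number $k$ of tagged particles.

Let $\Phi_{s,t}=(X_{s,t},V_{s,t})$ be the stochastic flow of (2), driven by a Brownian motion $B$. Put $P_{s,t}g=\mathbb E\,g\circ\Phi_{s,t}$ and $u=t-s$.

We use the following known result. For $A=0$, either sign of $\gamma$, any fixed $\sigma\ge0$ and $f_0\in C_c^\infty$, equation (3) has a global solution whose field is bounded on bounded time intervals. See [17] for $\sigma=0$ and [2] for $\sigma>0$.

**Lemma 4.** *If $A=0$, then (H) holds for all $T$. Under (H), the following hold uniformly in $N$.*

1. *$E$ and $\partial_tE$ are bounded with all their $x$-derivatives, and $f_t$ is bounded in the Schwartz space. Moreover $f^N_t\to f^\infty_t$ in that space, uniformly in $t$, and $\|E^N-E^\infty\|_\infty\le C|\sigma_N-\sigma_\infty|$.*
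2. *$\Phi_{s,t}$ preserves volume and its derivatives have deterministic bounds. Also $|\partial_vX_{s,t}|\le Cu$, and $\zeta^{-1}\le\langle\Phi_{s,t}z\rangle/\langle z\rangle\le\zeta$ with $\zeta=C(1+\sup_{[0,T]}|B|)$.*
3. *$\nabla_vP_{s,t}g(z)=\mathbb E[M\,g(\Phi_{s,t}z)]$, where $M=M_{s,t}(z)$ does not depend on $g$ and $\sigma\sqrt u\,M$ has uniform Gaussian tails. In particular,*
$$|\nabla_vP_{s,t}g|\le \frac C{\sigma\sqrt u}\big(\log N\;P_{s,t}|g|+N^{-10}\|g\|_\infty\big). \tag{5}$$
4. *There is $u_0>0$ such that, for $u\le u_0$, the map $v\mapsto X_{s,t}(x,v)$ is injective with Jacobian at least $u^3/C$. For $u\ge u_0$, the law of $X_{s,t}(z)$ has density at most $C\sigma^{-3}$.*

*Proof.* (1) and (2). The noise is additive and the drift $(v,b)$ is divergence free. So for smooth $b$ we have (2) and $f_t=\mathbb E f_0\circ\Phi_{0,t}^{-1}$. The constant in $\zeta$ depends on $b$ only through $\|b\|_\infty$. Hence $f_t\le C_m\langle z\rangle^{-m}$ for all $m$. By mollification and Girsanov's theorem, this bound holds for every bounded $b$.

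It follows that $E$ is log-Lipschitz. The noise cancels in the difference of two trajectories, so the flow and its inverse are locally Hölder with deterministic constants. The spatial density is then Hölder and rapidly decaying, and Schauder estimates give $E\in C^{1,\alpha}$. Repeating the argument gains one derivative at a time. The bounds on $\partial_tE$ follow from $\partial_tE=-K*\mathrm{div}_x\int vf\,dv$.

Next compare two solutions with amplitudes $\sigma,\sigma'$, on an interval where both fields obey a given bound. Their inverse flows differ by at most $C\int_0^t\|E-E'\|_\infty+C\zeta|\sigma-\sigma'|$. Therefore

$$\|E_t-E_t'\|_\infty\le C\|\langle z\rangle^7(f_t-f_t')\|_\infty\le C\int_0^t\|E_s-E_s'\|_\infty\,ds+C|\sigma-\sigma'|.$$

Gronwall's lemma and interpolation give the convergence statements.

If $A=0$, the cited theorems provide $f^N$ and $f^\infty$. Apply the last estimate on the maximal interval where $\|E^N_t\|_\infty\le\sup_{s\le T}\|E^\infty_s\|_\infty+1$. For large $N$ this interval must be $[0,T]$, which proves (H).

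(3) This is a Bismut formula, as in [11]. For a unit vector $e$, let $\xi(r)=(r-s)(t-r)^2u^{-2}e$. Adding $a(\xi,\xi')$ to a trajectory changes its initial velocity by $ae$ and leaves its endpoint unchanged. Apply Girsanov's theorem and differentiate at $a=0$. This gives the formula with

$$e\cdot M=-\sigma^{-1}\int_s^t\big(\xi''-\nabla b_r(X_{s,r})\xi\big)\cdot dB_r .$$

The integral has quadratic variation at most $C/u$. Truncating $\sigma\sqrt u|M|$ at $\log N$ gives (5).

(4) The linearized equation gives $\partial_vX_{s,t}=u(I+O(u^2))$ everywhere, which proves the first claim. For the second, write the increments of $B$ on $[t-u_0,t]$ as a bridge plus a linear function with independent Gaussian slope $\xi$. Then $\partial_\xi X_{s,t}=\frac12\sigma u_0^2(I+O(u_0^2))$. Condition on everything except $\xi$ and change variables. ∎

## 3. The stopped system

We may assume $\kappa\le1/10$. For a small $\omega\in(0,1/100)$, set

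$$L=N^\omega,\quad R=L^4,\quad\Lambda=L^7,\quad r_*=\frac1{NL^6},\quad q=\frac{10}\omega,\quad p=\frac q{q-1},$$

$$\varepsilon=N^{-1/3},\qquad\delta=\varepsilon N^{\kappa/4},\qquad\rho=\varepsilon N^{\kappa/2}.$$

Thus $N^{1/q}=L^{1/10}$ and $\sigma\ge\varepsilon N^\kappa$. Let $\mathbb B=\{z\in\mathbb R^6:|z|\le R\}$.

**Conventions.** We write $X\lessapprox Y$ if $X\le L^{C_0}Y$ for large $N$, where $C_0$ is an *absolute* constant. Only finitely many such constants occur. We fix $\omega$ so small that $L^{C_0}\le N^{\min(\kappa,\theta)/8}$ for all of them. For Theorem 2, take $\theta=\kappa$. Constants $C$ may depend on $\omega$.

A statement holds *w.o.p.* on an event if the probability that the event occurs and the statement fails is at most $C_mN^{-m}$ for every $m$. The constants $C_m$ are uniform in times and test functions. Polynomially many such statements can be combined. If a statement holds w.o.p. at each time, then by Fubini's theorem and Markov's inequality it holds w.o.p. outside a set of times of measure $N^{-m}$. We may therefore integrate w.o.p. bounds on polynomially bounded quantities in time.

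**Splitting the force.** Choose a smooth radial $\phi_1$ equal to $\phi$ for $|x|\ge1$. Put $\phi_r(x)=r^{-1}\phi_1(x/r)$ and $K_r=-\nabla\phi_r$. Define

$$\psi=\phi_{r_*}-\phi_\varepsilon,\qquad S=-\nabla\psi .$$

Both are supported in $|x|\le\varepsilon$. We have $S(0)=0$ and

$$|\psi|\le\frac C{r_*+|x|},\qquad |S|\le\frac C{(r_*+|x|)^2},\qquad\|S\|_p\le C\varepsilon^{1-3/q}\lessapprox\varepsilon .$$

From now on, $Z_i$ solves (1) with $K_{r_*}$ in place of $K$. The force on particle $i$ is $b(X_i)+\Delta_i$, where

$$\Delta_i=D_t(X_i)+\frac1N\sum_jS(X_i-X_j),\qquad D_t=K_\varepsilon*\mu_t-E_t .$$

Put $a_t=\|D_t\|_\infty$ and $\eta_t=\mu_t-f_t$.

Set $\tau=0$ if two initial positions are within distance $1/N$. Otherwise let $\tau$ be the first time in $[0,T]$ at which one of the following conditions fails, with $\tau=\infty$ if none does:

- (a) $\max_i|Z_i|<R$;
- (b) $\||\psi|*\mu_t\|_\infty<\Lambda$;
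- (c) $a_t<\delta$;
- (d) $\min_{i\ne j}|X_i-X_j|>r_*$.

By (d), **the system coincides with the exact system (1) before $\tau$.**

**Norms.** For functions on $\mathbb R^6$, define

$$\|h\|_*=\int|h|\langle z\rangle^{-7}dz,\qquad\|h\|_\#=\|h\|_*+\frac{\|h\|_\infty}N,\qquad |||g|||=(\varepsilon\|g^2\|_\#)^{1/2}+\|\nabla g\|_\# .$$

By Lemma 4(2), $P_{s,t}$ is uniformly bounded for all three norms. Also $\langle|h|,f_t\rangle\le C\|h\|_*$. Interpolation between $L^1$ and $L^\infty$ gives

$$\|h\|_{L^p(\mathbb B)}\le N^{1/q}\Big(\int_{\mathbb B}|h|+\frac{\|h\|_\infty}N\Big)\lessapprox\|h\|_\#. \tag{6}$$

## 4. A hierarchy with random weights

Let $1\le k\le N$, and let $w\ge0$ be a process that is bounded before $\tau$. Denote by $[w]_{k,t}$ the $L^q$ norm of the density of the measure

$$\mathbb E\big[w_t\,;\ t<\tau,\ (Z_1(t),\dots,Z_k(t))\in\cdot\,\big].$$

This measure is supported in $\mathbb B^k$. Its density is bounded for fixed $N$, because the full law has density at most $\|f_0\|_\infty^N$ and all particles lie in $\mathbb B$ before $\tau$. For $w=1$, we call the density $F_k(t)$. For $i\le k$, put

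$$O_i=\frac1N\sum_{j>k}|S(X_i-X_j)|.$$

**Lemma 5.** *Let $w>0$ satisfy $dw=w(\alpha\,ds+\sum_{i\le N}\beta_i\cdot dB_i)$. Suppose that before $\tau$,*

$$\alpha\le C_1k+\alpha',\qquad\alpha'\ge0,\qquad|\beta_i|\le C_1\quad(i\le k),$$

*and that all these processes are bounded before $\tau$ for fixed $N$. Then, with $C=C(C_1,q)$,*

$$[w]_{k,t}^2\le Ce^{Ckt}[w]_{k,0}^2+C\int_0^te^{Ck(t-s)}\,\Sigma(s)\,ds,$$

*where*

$$\Sigma(s)=\frac1k[w\alpha']_{k,s}^2+\frac1{\sigma^2}\sum_{i\le k}[wO_i]_{k,s}^2.$$

*Proof.* Consider the generator that retains the short-range forces among the first $k$ particles:

$$\mathcal L_k=\sum_{i\le k}\Big(v_i\cdot\nabla_{x_i}+\Big(b(x_i)+\frac1N\sum_{j\le k}S(x_i-x_j)\Big)\cdot\nabla_{v_i}+\frac{\sigma^2}2\Delta_{v_i}\Big).$$

Take $0\le h_t\in C_c^\infty$ with $\|h_t\|_p=1$, and solve $(\partial_s+\mathcal L_k)h_s=0$ backward in time. The solution is nonnegative, smooth in space and rapidly decaying. Since the drift is divergence free,

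$$\frac d{ds}\|h_s\|_p^p=\frac{\sigma^2}2p(p-1)\sum_{i\le k}\int h_s^{p-2}|\nabla_{v_i}h_s|^2.$$

(To justify this at the zeros of $h$, replace $h^p$ by $(h+c)^p-c^p$ and let $c\downarrow0$.) Hölder's inequality gives $\|\nabla_{v_i}h\|_p^2\le\|h\|_p^{2-p}\int h^{p-2}|\nabla_{v_i}h|^2$. Hence

$$\|h_s\|_p\le1,\qquad\sum_{i\le k}\int_0^t\|\nabla_{v_i}h_s\|_p^2\,ds\le\frac{2q}{\sigma^2}. \tag{7}$$

On $\{t_0<\tau\}$, apply Itô's formula to $w_sh_s(Z_1,\dots,Z_k)$ between $t_0$ and $t\wedge\tau$. Since $a_s\le\delta\le\sigma$, the drift is at most

$$w\Big((C_1k+\alpha')h_s+\sum_{i\le k}(C\sigma+O_i)|\nabla_{v_i}h_s|\Big).$$

Take expectations. The terminal contribution from $\{\tau\le t\}$ is nonnegative and can be dropped. Use Hölder's inequality, Cauchy–Schwarz and (7), and then take the supremum over $h_t$. For $t-t_0\le1/k$ this yields

$$[w]_{k,t}^2\le C[w]_{k,t_0}^2+C\int_{t_0}^t\big(k[w]_{k,s}^2+\Sigma(s)\big)ds.$$

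Gronwall's lemma removes the term $k[w]^2_{k,s}$ at the cost of a constant. Iterating over intervals of length $1/k$ finishes the proof. ∎

**Proposition 6.** *For all $t\le T$ and $k\le N$,*

$$\|F_k(t)\|_q\le C^k,\qquad\|e^{|v|^2/(2\Lambda)}F_1(t)\|_q\le C. \tag{8}$$

*For deterministic bounded $h\ge0$ and $g\in C_b^\infty$, w.o.p. on $\{t<\tau\}$,*

$$\langle h,\mu_t\rangle\le L^{1/2}\Big(\int_{\mathbb B}h+\frac{\|h\|_\infty}N\Big)\lessapprox\|h\|_\#, \tag{9}$$

$$|\langle g,\eta_t\rangle|\le L^{C_0}\varepsilon|||g|||+2\int_0^ta_s\,\langle|\nabla_vP_{s,t}g|,\mu_s\rangle\,ds, \tag{10}$$

$$|\langle g,\eta_t\rangle|\lessapprox\Big(\varepsilon+\sup_{s\le t}a_s\Big)|||g|||. \tag{11}$$

*Proof.* **Step 1: the weights.** Fix $t$ and $g$ with $|||g|||\le1$, so that $\|g\|_\infty\le N\varepsilon$. Let $1\le\lambda\le1/(4\varepsilon)$ and $\tilde g=g-\langle g,f_t\rangle$. For $s\le t$, put

$$G_s=1+\frac\lambda NP_{s,t}\tilde g,\qquad m_s=|\nabla_vP_{s,t}g|,\qquad\Gamma_s=\int_0^sa_r\langle m_r,\mu_r\rangle\,dr.$$

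Then $\frac12\le G_s\le\frac32$, $\langle G_0,f_0\rangle=1$ and $\|m_s\|_\#\le C$. Define

$$e_k=\frac12\sum_{i\le k}|V_i|^2+\frac1N\sum_{i<j\le k}\psi(X_i-X_j),\qquad w_k=e^{e_k/\Lambda-2\lambda\Gamma_s}\prod_{j>k}G_s(Z_j).$$

Write $n_k(s)=[w_k]_{k,s}$, with $n_k=0$ for $k>N$.

By (b), before $\tau$ we have $e_{k+1}\ge e_k-\Lambda$, whatever the sign of $\gamma$. Hence

$$w_k\le Cw_{k+1}. \tag{12}$$

Also by (b), the potential part of $e_k$ has modulus at most $k\Lambda$. Initial independence and $\langle G_0,f_0\rangle=1$ therefore give $n_k(0)\le C^k$.

**Step 2: their drift.** The internal forces conserve $e_k$. Since $|V_i|\le R\le\Lambda$, the factor $e^{e_k/\Lambda}$ has relative drift at most $Ck+\sum_{i\le k}O_i$. Its relative diffusion coefficients $\sigma V_i/\Lambda$ are bounded.

The function $G_s$ solves the backward equation of (2). So $G_s(Z_j)$ has relative drift at most

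$$\frac{2\lambda}Nm_s(Z_j)\Big(a_s+\frac1N\sum_l|S(X_j-X_l)|\Big).$$

The factor $e^{-2\lambda\Gamma_s}$ absorbs the terms containing $a_s$. There are no cross-variations, since different factors are driven by different Brownian motions. Using $m_s\le CN$ for the terms with $l\le k$, we see that Lemma 5 applies with

$$\alpha'=C\lambda\sum_{i\le k}O_i+\frac{2\lambda}{N^2}\sum_{j,l>k}m_s(Z_j)|S(X_j-X_l)|.$$

**Step 3: closing the hierarchy.** Both $w_k$ and $\tau$ are symmetric in the particles $j>k$. Exchangeability, (12) and Hölder's inequality in $z_{k+1}\in\mathbb B$ give

$$[w_kO_i]_{k,s}\le C\big[w_{k+1}|S(X_i-X_{k+1})|\big]_{k,s}\le CR^3\|S\|_p\,n_{k+1}\lessapprox\varepsilon\, n_{k+1}. \tag{13}$$

In the same way, by (6), the second term of $\alpha'$ contributes at most

$$C\lambda\,\|m_s(z)S(x-x')\|_{L^p(\mathbb B^2)}\,n_{k+2}\lessapprox\lambda\varepsilon\,n_{k+2}.$$

Thus $\Sigma\le kL^{C_0}\varepsilon^2(\sigma^{-2}+\lambda^2)(n_{k+1}^2+n_{k+2}^2)$ for an absolute $C_0\ge1$. Choose $\lambda=(\varepsilon L^{C_0})^{-1}$. Since $\varepsilon/\sigma\le N^{-\kappa}$, we obtain

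$$n_k(s)^2\le C^ke^{Cks}+o(1)\,k\int_0^se^{Ck(s-r)}\big(n_{k+1}^2+n_{k+2}^2\big)(r)\,dr,$$

where $o(1)\to0$ uniformly in $k$, $t$ and $g$.

The quantity $Y=\sup_{k,s}n_k(s)^2C^{-k}e^{-(C+1)ks}$ is finite. Since $k\int_0^se^{-k(s-r)}dr\le1$, it satisfies $Y\le1+o(1)Y$. Therefore, with a new constant,

$$n_k(s)\le C^k\qquad(k\le N,\ s\le t). \tag{14}$$

**Step 4: consequences.** Taking $g=0$ and using $e_k\ge-k\Lambda$ gives (8).

For (9), normalize $h$ so that the bracket equals $1$. Expand the $m$-th power according to the number $k$ of distinct indices. By (8) and (6),

$$\mathbb E[\langle h,\mu_t\rangle^m;t<\tau]\le C_m\sum_{k\le m}\int h^{\otimes k}F_k\le C_mL^{m/10}.$$

Markov's inequality gives (9).

For general $g$, (14) gives $\mathbb E[w_1(t);t<\tau]\le CR^6$. Now use $e_1\ge0$, the inequality $\log(1+y)\ge y-y^2$ for $|y|\le\frac12$, and Markov's inequality. W.o.p. on $\{t<\tau\}$,

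$$\lambda\langle g,\eta_t\rangle-\frac{\lambda^2}N\langle\tilde g^2,\mu_t\rangle-2\lambda\Gamma_t\le L.$$

By (9), $\langle\tilde g^2,\mu_t\rangle\lessapprox1/\varepsilon$. Also $\lambda/(N\varepsilon)\le\varepsilon$. Dividing by $\lambda$ and repeating the argument for $-g$ proves (10). Finally, (11) follows from (10) by applying (9) to $m_s$. ∎

## 5. Proof of Theorem 1

**Proposition 7.** *For large $N$, $\mathbb P(\tau\le T)\le L^{-1}$. Moreover, w.o.p. on $\{\tau>0\}$,*

$$\sup_{t\le\tau\wedge T}a_t\lessapprox\varepsilon. \tag{15}$$

*Proof.* Before $\tau$, the functions $D_t(y)$ and $|\psi|*\mu_t(y)$ are $N^4$-Lipschitz in $(t,y)$. Both have modulus at most $\varepsilon$ for $|y|\ge N$. To bound them up to and including time $\tau\wedge T$, it therefore suffices to bound them on a grid of mesh $N^{-10}$ in $[0,T]\times\{|y|\le N\}$, at grid times $t<\tau$.

**Time zero.** Two initial positions are within $1/N$ with probability $O(1/N)$. Condition (a) holds because $f_0$ has compact support. The independent summands of $|\psi|*\mu_0(y)$ are at most $CL^6$ and have total mean $O(\varepsilon^2)$. Those of $K_\varepsilon*\mu_0(y)$ are $O(\varepsilon)$ and have total variance $O(\varepsilon^2)$. Also $K_\varepsilon*f_t-E_t=O(\varepsilon)$. Bernstein's inequality on the grid gives (b) and (c) w.o.p. Hence $\mathbb P(\tau=0)\le C/N$.

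**Condition (a).** Since $R^2/\Lambda=L$, (8) shows that $\max_i|V_i(t)|\le R/(4+4T)$ w.o.p. on $\{t<\tau\}$. The forces are at most $N^3$, so between grid times the velocities change by at most $1$ w.o.p. Integrating the velocities gives $\max_i|Z_i|\le R/2$ up to $\tau\wedge T$, w.o.p. on $\{\tau>0\}$.

**Condition (b).** Apply (9) to $h(z)=|\psi(y-x)|$. This gives $|\psi|*\mu_t(y)\le CL^{13/2}\le\Lambda/2$ w.o.p. on $\{t<\tau\}$.

**Condition (c).** Fix $t$ and $y$. All bounds in this step hold w.o.p. on $\{t<\tau\}$. Componentwise,

$$D_t(y)=\langle g_1+g_2,\eta_t\rangle+O(\varepsilon),\qquad g_1=K_\rho(y-x),\quad g_2=(K_\varepsilon-K_\rho)(y-x).$$

Direct integration gives $|||g_1|||+|||g_2|||\le C\log N$ and $\|g_2\|_\#\le C\rho$.

By (5), $\|\nabla_vP_{s,t}g_2\|_\#\lessapprox\rho/(\sigma\sqrt u)$. So (9) and (10) give

$$|\langle g_2,\eta_t\rangle|\lessapprox\varepsilon+\delta\rho/\sigma\le2\varepsilon.$$

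For $g_1$, put $\ell=(\rho^2+|x-y|^2)^{-3/2}$. Since $g_1$ depends only on $x$, Lemma 4(2) gives $|\nabla_vP_{s,t}g_1|\le Cu\,P_{s,t}\ell$. Furthermore,

$$\langle P_{s,t}\ell,f_s\rangle=\langle\ell,f_t\rangle\le C\log N,\qquad|||P_{s,t}\ell|||\le C/\rho.$$

By (11), $|\langle P_{s,t}\ell,\eta_s\rangle|\lessapprox\delta/\rho=N^{-\kappa/4}$. Hence $\langle P_{s,t}\ell,\mu_s\rangle\le C\log N$, with no loss of a power of $L$.

Now apply (10) to $g_1$ and use the grid. W.o.p. on $\{\tau>0\}$,

$$a_t\le L^{C_0}\varepsilon+C\log N\int_0^t(t-s)a_s\,ds\qquad\text{for all }t\le\tau\wedge T.$$

Therefore $a_t\le L^{C_0}\varepsilon\cosh(T\sqrt{C\log N})\lessapprox\varepsilon$. This proves (15), and in particular $a_t\le\delta/2$.

**Condition (d).** An attracting pair speeds up as it approaches, so the bound on $F_2$ in (8) is insufficient. We improve it by using the energy and momentum of the pair. Take $k=2$ and

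$$W=\Big(1+\frac{e_2^2}{R^2}\Big)\langle Z_1+Z_2\rangle^7.$$

The internal force cancels in both $de_2$ and $d(Z_1+Z_2)$. Before $\tau$, the drift of $e_2/R$ has modulus at most $C+O_1+O_2$. That of $Z_1+Z_2$ has modulus at most $C\langle Z_1+Z_2\rangle+O_1+O_2$. Both processes have bounded diffusion coefficients. So Lemma 5 applies to $W$ with $\alpha'=C(O_1+O_2)$.

We have $W\lessapprox1$ before $\tau$. Arguing as in (13),

$$\Sigma\lessapprox\varepsilon^2\sigma^{-2}\|F_3\|_q^2\le CN^{-2\kappa}.$$

On $\{\tau>0\}$ the initial distances exceed $1/N$, so $W(0)\le C$. Viewing $W$ as a function of $(z_1,z_2)$, we conclude that

$$\|WF_2(t)\|_q\le C. \tag{16}$$

If (d) fails at time $\tau\in(0,T]$, some pair has crossed the shell $r_*<|x_1-x_2|<2r_*$ before $\tau$. Put $v_{12}=v_1-v_2$ and

$$\Xi=W^{-1}|v_{12}|\,1_{\{r_*<|x_1-x_2|<2r_*\}}\,1_{\mathbb B^2}.$$

A crossing requires a relative path length of at least $r_*$ in the shell. By Markov's inequality and (16), its probability is at most $CN^2r_*^{-1}\|\Xi\|_p$.

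For fixed $z_1+z_2$ and $x_1-x_2$, we have $e_2=\frac14|v_{12}|^2+\text{const}$. After angular integration, $|v_{12}|\,dv_{12}=8\pi|v_{12}|^2\,de_2$. On the support of $\Xi$ we have $|v_{12}|^2\le4|e_2|+CL^6$ and $|e_2|\le2R^2$. Since $\langle z_1+z_2\rangle^{-7}$ is integrable,

$$\|\Xi\|_1\le Cr_*^3\int_{|e|\le2R^2}\frac{|e|+L^6}{1+e^2/R^2}\,de\le Cr_*^3L^{10}.$$

Also $\|\Xi\|_\infty\le2R$, so $\|\Xi\|_p\le Cr_*^3L^{10}N^{4/q}$. The crossing probability is thus at most

$$CN^2r_*^2L^{10.4}=CL^{-1.6}.$$

Adding the exceptional probabilities proves the proposition. ∎

*Proof of Theorem 1.* Take $\Omega_N=\{\tau>T\}$ and $c=\omega$. By (15) and (8),

$$\mathbb E[|\Delta_i(s)|;s<\tau]\lessapprox\varepsilon. \tag{17}$$

Since $b$ is Lipschitz, $\sup_t|Z_i-\bar Z_i|\le C\int_0^T|\Delta_i|\,ds$. This gives the first estimate.

For the second, take $h\in C_c^\infty(\mathbb R^{6k})$ with $0\le h\le1$, and let $h_s=P_{s,t}^{\otimes k}h$. Lemma 4(3) gives $|\nabla_{v_i}h_s|\le C/(\sigma\sqrt u)$. By Itô's formula and (17),

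$$\big|\mathbb E\,h_{t\wedge\tau}\big((Z_i(t\wedge\tau))_{i\le k}\big)-\langle h,f_t^{\otimes k}\rangle\big|\lessapprox k\varepsilon/\sigma.$$

Removing the stopping costs at most $\mathbb P(\tau\le T)$.

Finally, if $\sigma_\infty=0$, Lemma 4(1) gives $\sup_t|\bar Z_i-Z_i^{\rm VP}|\le C\sigma_N(1+\sup|B_i|)$. The last claim follows from the law of large numbers and Markov's inequality, using the first estimate with $\theta<\kappa$. ∎

## 6. Proof of Theorem 2

Now $\sigma\ge N^{-1/6+\kappa}$. For a kernel $H(z,z')$, define

$$Q_t(H)=\frac1{N^2}\sum_{i\ne j}H(Z_i,Z_j)-\langle H,\mu_t\otimes f_t+f_t\otimes\mu_t\rangle+\langle H,f_t\otimes f_t\rangle .$$

This is $\langle H,\eta_t\otimes\eta_t\rangle$ with the diagonal removed. It is the nonlinear term of the fluctuation equation.

**Proposition 8.** *Let $H(z,z')=K(x-x')\cdot U(z)$, with $U$ in a bounded subset of $C_b^\infty(\mathbb R^6;\mathbb R^3)$. Then, uniformly in $t\le T$,*

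$$\mathbb E[|Q_t(H)|;t<\tau]\lessapprox N^{-1/2-\kappa/2}.$$

*Proof.* Let $r=N^{-1/2-\kappa/2}$. By (8) and $\|K-K_r\|_p\lessapprox r$, replacing $K$ by $K_r$ costs $\lessapprox r$. Symmetrizing the kernel does not change $Q_t$. So we may take

$$H(z,z')=\tfrac12K_r(x-x')\cdot(U(z)-U(z')).$$

Let $H_s=P_{s,t}^{\otimes2}H$. For independent mean-field particles, every term of $Q_s(H_s)$ would be a martingale. Itô's formula therefore gives

$$dQ_s(H_s)=\frac2N\sum_iY_i\cdot(\Delta_i\,ds+\sigma\,dB_i), \tag{18}$$

where, with $\nabla_v$ acting on the first variable,

$$Y_i=\frac1N\sum_{j\ne i}\nabla_vH_s(Z_i,Z_j)-\langle\nabla_vH_s(Z_i,\cdot),f_s\rangle .$$

We always have $|Y_i|\le Cr^{-3}\le N^2$ and $|\Delta_i|\le N^3$. So the exceptional events of w.o.p. bounds are negligible in expectations.

**Initial term.** Hoeffding's decomposition and Jensen's inequality give

$$\mathbb E\,Q_0(H_0)^2\le CN^{-2}\langle H^2,f_t\otimes f_t\rangle\le\frac C{N^2r}. \tag{19}$$

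**Bound on $Y_i$.** Split $H=H'+H''$ according to $K_r=K_\varepsilon+(K_r-K_\varepsilon)$.

We have $\sup_z|||H'(z,\cdot)|||\le C\log N$. By the formula in Lemma 4(3), the function $g_z=\nabla_vH_s'(z,\cdot)$ satisfies $|||g_z|||\lessapprox1/(\sigma\sqrt u)$. Then (11) and (15) give

$$|\langle g_z,\eta_s\rangle|\lessapprox\frac\varepsilon{\sigma\sqrt u}\qquad\text{w.o.p. on }\{s<\tau\}.$$

The second derivatives of $H'_s$ are $O(\varepsilon^{-4})$, so a polynomial grid makes this bound uniform over $z\in\mathbb B$. We may thus take $z=Z_i$. The omitted diagonal term is at most $\|g_z\|_\infty/N\le\varepsilon|||g_z|||$.

For $H''$, put

$$J(z,z')=(r+|x-x'|)^{-2}1_{\{|x-x'|\le\varepsilon\}},\qquad J_s=P_{s,t}^{\otimes2}J.$$

Then $|H''|\le CJ$ and $\langle J_s(z,\cdot),f_s\rangle\le C\varepsilon$. Apply (5) to $H''$ and combine it with the bound for $H'$ and with (15). W.o.p. on $\{s<\tau\}$,

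$$|Y_1|\lessapprox\frac{\varepsilon+\bar J}{\sigma\sqrt u},\qquad|\Delta_1|\lessapprox\varepsilon+\bar S, \tag{20}$$

where $\bar J=\frac1N\sum_{j>1}J_s(Z_1,Z_j)$ and $\bar S=\frac1N\sum_{j>1}|S(X_1-X_j)|$.

**Moments.** If $k\le3$ and $0\le h\le N^{10}$, then (8) and interpolation give $\int hF_k\lessapprox\int_{\mathbb B^k}h+N^{-10}$. The boundedness of $P_{s,t}$ for $\|\cdot\|_*$ and Jensen's inequality give, uniformly in $z$,

$$\int_{\mathbb B}J_s(z,z')\,dz'\lessapprox\varepsilon,\qquad\int_{\mathbb B}J_s(z,z')^2\,dz'\lessapprox\frac1r.$$

Separate equal and distinct indices. With all expectations restricted to $\{s<\tau\}$, we obtain

$$\mathbb E\bar S+\mathbb E\bar J\lessapprox\varepsilon,\qquad\mathbb E\bar J^2\lessapprox\varepsilon^2+\frac1{Nr},\qquad\mathbb E\,\bar S\bar J\lessapprox\varepsilon^2+\frac{I}N, \tag{21}$$

where $I=\int_{\mathbb B^2}|S(x-x')|J_s(z,z')\,dz\,dz'$. There are three bounds on $I$.

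- For all $u$, $I\lessapprox1/r$. On $|x-x'|<r$, use $J_s\le r^{-2}$. On the complement, use $|S|\le CJ$ and Cauchy–Schwarz.
- For $u\le u_0$, $I\lessapprox\varepsilon^2u^{-3}$. Indeed, Lemma 4(4) gives $\int J_s\,dv'\le C\varepsilon u^{-3}$, and $\|S\|_1\le C\varepsilon$.
- For $u\ge u_0$, $I\lessapprox\varepsilon^2\sigma^{-3}$. Indeed, Lemma 4(4) gives $J_s\le C\varepsilon\sigma^{-3}$.

**Drift term.** Splitting the integral at $u=(\varepsilon^2r)^{1/3}$ gives

$$\int_0^\infty u^{-1/2}\min(r^{-1},\varepsilon^2u^{-3})\,du\le C\varepsilon^{1/3}r^{-5/6}.$$

By (20) and (21), the drift of (18), integrated up to $t\wedge\tau$, has $L^1$ norm

$$\lessapprox\frac{\varepsilon^2}\sigma+\frac{\varepsilon^{1/3}r^{-5/6}}{N\sigma}+\frac{\varepsilon^2}{N\sigma^4}\le N^{-1/2-\kappa}+N^{-19/36-7\kappa/12}+N^{-1}\le3r.$$

**Martingale term.** For $u<N^{-20}$, use $|Y_1|\le N^2$. For larger $u$, use (20) and (21). The stopped martingale in (18) has second moment

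$$\frac{4\sigma^2}N\int_0^t\mathbb E[|Y_1|^2;s<\tau]\,ds\lessapprox\frac1N\Big(\varepsilon^2+\frac1{Nr}\Big)\le\frac2{N^2r}.$$

Finally, $(N^2r)^{-1/2}\le r$ because $\kappa\le1/10$. Together with (19), this proves the proposition. ∎

*Proof of Theorem 2.* Integration by parts gives

$$\mathcal K_s\chi(z')=-\int K(x-x')\cdot\nabla_vf_s(z)\,\chi(z)\,dz.$$

So $\mathcal K_s$ is bounded on every $C_b^m$, uniformly in $N$. Equation (4) with $(f^N,\sigma_N)$ is the Volterra equation

$$\chi_s^N=P_{s,t}\chi+\int_s^tP_{s,s'}\mathcal K_{s'}\chi^N_{s'}\,ds'.$$

It has a unique solution, bounded in every $C_b^m$ uniformly in $N$. By Lemma 4(1), Gronwall's lemma and interpolation, $\chi^N_s$ converges in $C_b^1$, uniformly in $s$, to the solution for $(f^\infty,\sigma_\infty)$.

On $\{\tau>T\}$, Itô's formula and (3) give

$$\langle\chi,\eta_t\rangle=\langle\chi^N_0,\eta_0\rangle+\frac\sigma N\sum_i\int_0^t\nabla_v\chi^N_s(Z_i)\cdot dB_i+\int_0^tQ_s\big(K(x-x')\cdot\nabla_v\chi^N_s(z)\big)\,ds.$$

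By Propositions 7 and 8, the last term is $o(N^{-1/2})$ in probability.

Multiply by $\sqrt N$ and replace $Z_i$ by $\bar Z_i$ in the stochastic integrals. By Itô's isometry, the error has second moment at most $C\,\mathbb E[1\wedge\sup_s|Z_1-\bar Z_1|]$. This tends to zero by Theorem 1. Hence

$$\sqrt N\langle\chi,\eta_t\rangle=\frac1{\sqrt N}\sum_i\Big(\chi_0^N(Z_i(0))-\langle\chi_0^N,f_0\rangle+\sigma_N\int_0^t\nabla_v\chi_s^N(\bar Z_i)\cdot dB_i\Big)+o_{\mathbb P}(1).$$

For each $N$, the summands are i.i.d. and centered, with uniformly bounded fourth moments. For finitely many pairs $(t,\chi)$, their covariances converge to those in the statement. Lyapunov's central limit theorem completes the proof. ∎
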